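# Exact distance labels of size Õ(n^{1/3}) for unweighted planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the vertices of every unweighted undirected planar graph on $n$ vertices can be given labels of $O(n^{1/3}\log^5 n)$ bits, so that the distance between any two vertices is determined by their two labels. This matches the $\Omega(n^{1/3})$ lower bound of Gavoille, Peleg, Pérennes and Raz up to logarithmic factors. The best previous upper bound was $O(\sqrt n)$. We obtain the same optimal exponent for hub labelings.

## 1. Introduction

A *distance labeling* assigns a bit string to each vertex of a graph so that $d(u,v)$ can be computed from the strings of $u$ and $v$ alone. A *hub labeling* [CHKZ] is the special case in which each vertex $v$ stores its distances to a set $S(v)$ of vertices, and $S(u)\cap S(v)$ always contains a vertex of a shortest $u$–$v$ path. Graphs are undirected and unweighted unless stated otherwise.

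### Previous results

Gavoille, Peleg, Pérennes and Raz [GPPR] proved in 2001 that planar graphs need labels of $\Omega(n^{1/3})$ bits and admit labels of $O(\sqrt n\log n)$ bits, using $O(\sqrt n)$ hubs. Gawrychowski and Uznański [GU] improved the upper bound to $O(\sqrt n)$ bits. The polynomial gap has remained a central open problem on labeling schemes.

Abboud, Gawrychowski, Mozes and Weimann [AGMW] showed that the usual counting method cannot raise the lower-bound exponent. Kosowski, Uznański and Viennot [KUV] record the belief that $\sqrt n$ is nevertheless the right answer, as it is for weighted planar graphs. They cite the gap as motivation for new lower-bound techniques. Recently, Rotbart and Weimann [RW] obtained labels of size $O(n^{1/3}\log^2 n)$ in the special case where all labeled vertices lie on one face.

### New results

We determine the exponent in general.

**Theorem 1.** Every planar graph on $n$ vertices has

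1. a distance labeling with $O(n^{1/3}\log^5 n)$ bits per vertex, and
2. a hub labeling with $O(n^{1/3}\log^6 n)$ hubs per vertex.

Both can be constructed deterministically in polynomial time.

The bounds hold for every vertex. Both are optimal up to logarithmic factors by [GPPR], since a hub and its distance take $O(\log n)$ bits. The main step is a bound for short distances.

**Theorem 2.** For every integer $D\ge1$, every $n$-vertex planar graph has labels of $O(\sqrt D\log^6 n)$ bits that determine an upper bound on $d(u,v)$, and this upper bound is exact whenever $d(u,v)\le D$.

We also obtain the full transition from the unweighted bound to the weighted one.

**Corollary 3.** For integers $1\le W\le\sqrt n$, the optimal label size for $n$-vertex planar graphs with edge lengths in $\{1,\dots,W\}$ is $(nW)^{1/3}$, up to polylogarithmic factors.

### Outline

Standard reductions leave the following problem. Given a path $q_1\dots q_k$ on a face, compute $\min_i\,(d(u,q_i)+d(q_i,v))$ from labels of size about $\sqrt k$.

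We divide the path hierarchically into windows. On a window, the distances from $v$ consist of an offset and a *pattern*. If $u$ stores an entry for the optimal window and the pattern of $v$ on it, then adding the offset of $v$ gives the answer. The difficulty is that $u$ may need many such entries as $v$ varies.

Proposition 5 removes this difficulty by declaring an average vertex exceptional on about $\sqrt k$ windows. After that, roughly speaking, each additional pattern needed on a window forces a $1/\sqrt k$ fraction of all vertices to rank that window first or second. So only about $\sqrt k$ additional patterns can be needed.

Distance patterns come from Li and Parter [LP]; see also [FMW]. Combining noncrossing of paths with unit increments is the idea behind the unit-Monge technique of [AGMW]. We also use additively weighted Voronoi cells, as in [Cab], and standard separator arguments [LT, Tho]. The new ingredient is Proposition 5.

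Throughout, $n\ge2$ and $L=\log_2 n$. We assume graphs are connected, since components can be labeled separately.

## 2. Distances to a facial path

Let $H$ be a connected plane graph with at most $n$ vertices. Let $Q=q_1\dots q_k$, with $k\ge2$, be a *facial path*: a path that is a contiguous part of the boundary walk of a face. We call the elements of $[k]=\{1,\dots,k\}$ *sites* and arrange them in the cycle $1,2,\dots,k,1$. For a vertex $v$, put
$$g_v(i)=d_H(q_i,v).$$
This function is integer valued, and $|g_v(i+1)-g_v(i)|\le1$ for $i<k$.

The following consequence of planarity is standard.

**Lemma 4.** For any vertices $x,y$, the function $h=g_y-g_x$ cannot rise, fall, rise and fall during one tour of the cycle. That is, its nonzero increments change sign at most twice cyclically.

*Proof.* Otherwise $h$ has two plateaus that are local maxima. Choose $a$ on one and $c$ on the other, with $h(a)\le h(c)$. Let $b$ and $b'$ be the sites immediately after and before the plateau of $a$. Then $a,b,c,b'$ are distinct and in cyclic order, and $h(b),h(b')<h(a)$.

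Let $A=\{w: d_H(w,y)-d_H(w,x)\ge h(a)\}$. A shortest path from a vertex of $A$ to $x$ stays in $A$. A shortest path from a vertex outside $A$ to $y$ stays outside $A$. Hence there are vertex-disjoint paths from $q_a$ to $q_c$ and from $q_b$ to $q_{b'}$. This is impossible, because their endpoints alternate around a face. ∎

Halve the interval $[k]$ recursively down to single sites. The nodes of the resulting binary tree, other than the root, are the *windows*. For a window $I=[l,r]$:

- the *pattern* of $v$ on $I$ is the function $i\mapsto g_v(i)-g_v(l)$ on $I$;
- the *slope* of $v$ on $I$ is $t_I(v)=g_v(r)-g_v(l)$, an integer of absolute value less than $|I|$.

Call $f:[k]\to\mathbb R$ *generic* if its values are distinct modulo 1. Given such an $f$, write
$$F_v(i)=f(i)+g_v(i),\qquad F_v(I)=\min_{i\in I}F_v(i).$$
The vertex $v$ *prefers* $I$ to $J$ if $F_v(I)<F_v(J)$. This ranks any family $\mathcal I$ of pairwise disjoint windows without ties. The *cell* $V_I$ of $I\in\mathcal I$ is the set of vertices of $H$ that rank $I$ first in $\mathcal I$.

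**Proposition 5.** Let $Z$ be a set of $N\ge1$ vertices of $H$. One can compute in polynomial time a set $Z_I\subseteq Z$ for each window $I$, with the following properties.

(a) $Z_I=Z$ when $|I|=1$, and $\sum_I|Z\setminus Z_I|=O(N\sqrt k\,L^2)$.

(b) Members of $Z_I$ with the same slope on $I$ have the same pattern on $I$.

(c) For every generic $f$ and every family $\mathcal I$ of pairwise disjoint windows,
$$\sum_{I\in\mathcal I}\bigl|\{t_I(v):v\in Z_I\cap V_I\}\bigr|=O\bigl(L|\mathcal I|+L^2\sqrt k\bigr).$$

The sets $Z_I$ do not depend on $f$ or $\mathcal I$.

## 3. Proof of Proposition 5

For each window we prune $Z$ twice, first to a set $Y_I$ and then to $Z_I$. When the window $I=[l,r]$ is fixed, we write $t$ for $t_I$.

### 3.1 Ordering the patterns

Two vertices $x,y$ *conflict* on $I$ if $g_y-g_x$ is not monotone on $I$. This depends only on their patterns. Vertices with equal slopes and different patterns always conflict.

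Let $E_I$ be the number of unordered conflicting pairs in $Z$. A conflict places a sign change of the increments inside $I$. By Lemma 4, a pair conflicts on at most two windows of any one depth. Thus, for each depth,
$$\sum_{I\text{ at that depth}}E_I\le N^2 .$$

We remove all conflicts on $I$ in two stages.

First, for each slope value keep only the vertices with the most common pattern of that slope. Suppose $m$ vertices of some slope are removed. Each of them conflicts with at least $m$ vertices of that slope, which gives at least $m^2/2$ conflicting pairs. There are fewer than $2|I|$ slopes. By Cauchy–Schwarz, this stage removes at most $2\sqrt{|I|E_I}$ vertices.

The survivors form fewer than $2|I|$ blocks, each with a single pattern. While two nonempty blocks conflict, let $m$ be the size of the smaller one and remove $m$ vertices from each. Every step empties a block and accounts for $m^2$ conflicting pairs not counted in other steps. So this stage removes at most $2\sqrt{2|I|E_I}$ vertices.

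Let $Y_I$ be the remaining set. Then $|Z\setminus Y_I|\le5\sqrt{|I|E_I}$. By Cauchy–Schwarz, these numbers sum to at most $5N\sqrt k$ at each depth, and to $O(N\sqrt k\,L)$ overall. Since $Y_I$ has no conflicts,
$$x,y\in Y_I,\quad t(x)\le t(y)\quad\Longrightarrow\quad g_y-g_x\text{ is nondecreasing on }I. \tag{1}$$
In particular, (b) holds for every subset of $Y_I$.

### 3.2 Removing thin pairs

Fix $I=[l,r]$ and put $\rho=N/\sqrt k$. For a site $p\notin I$, say that $y$ *dominates $x$ at $p$* if
$$g_y(p)-g_x(p)\ \ge\ \max_{i\in I}\bigl(g_y(i)-g_x(i)\bigr).$$
Informally, whatever $f$ is, $y$ favors $I$ over $p$ at least as strongly as $x$ does. Every vertex dominates itself.

Halve the integer interval $[-|I|+1,|I|-1]$ of possible slopes recursively down to single values. Call the nodes of this second tree *slabs*. For a slab $T$, let $Y_T$ be the set of members of $Y_I$ with slope in $T$.

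If $T$ has lower child $T^-$ and upper child $T^+$, a *$T$-pair* is a pair $(v,v')\in Y_{T^-}\times Y_{T^+}$. It is *thin* if there is a site $p\notin I$, called a *witness*, such that at most $\rho$ members of $Y_T$ dominate $v$ or $v'$ at $p$.

**Lemma 6.** Any family of pairwise vertex-disjoint thin $T$-pairs has at most $9\rho|T|$ members.

*Proof.* Assume the family is nonempty. Then $\rho\ge2$, since vertices dominate themselves.

Fix a witness for each pair. Draw an arc from one pair to another if a member of the second dominates a member of the first at the witness of the first. All out-degrees are at most $\rho$. Hence some independent set contains at least a fraction $1/(2\rho+1)\ge1/(3\rho)$ of the pairs. It suffices to show that an independent family
$$(v_1,v_1'),\dots,(v_M,v_M')$$
has $M\le3|T|$. We may assume $M\ge2$.

Number the pairs so that their witnesses $p_1,\dots,p_M$ appear in this order, with repetitions allowed, as we go around the cycle from $r+1$ to $l-1$. Adding a constant to a function $g_v$ does not affect slopes, domination or Lemma 4. So within this proof we normalize $g_v(r)=0$ for all $v$.

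*Two inequalities.* Let $x$ belong to pair $i$ and $y$ to pair $j\ne i$, with $t(x)\le t(y)$. Put $h=g_y-g_x$. By (1), $h$ is nondecreasing on $I$, from $h(l)=t(x)-t(y)$ to $h(r)=0$. By independence, $y$ does not dominate $x$ at $p_i$, and $x$ does not dominate $y$ at $p_j$. Therefore
$$h(p_i)<0,\qquad h(p_j)>t(x)-t(y). \tag{2}$$

Suppose also that $i<j$ and $t(x)<t(y)$. Then $h$ rises from $l$ to $r$, falls from $r$ to $p_i$, and falls from $p_j$ to $l$. By Lemma 4 it cannot rise between $p_i$ and $p_j$. So in this case
$$0>h(p_i)\ge h(p_{i+1})\ge\dots\ge h(p_j)>-|T|. \tag{3}$$

*A potential.* Let $w=v_M'$. Its slope exceeds that of every $v_i$. For $1\le j\le M-1$, let $x_j$ be the last vertex of least slope among $v_1,\dots,v_j$. Call $j$ a *record* if $x_j=v_j$, and let $R$ be the number of records. Define
$$\Phi_j=g_{x_j}(p_j)-g_w(p_j).$$
For $j\le M-2$, also define
$$\partial_jv=g_v(p_{j+1})-g_v(p_j),\qquad \delta_j=\partial_jx_j-\partial_jw .$$
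Applying (3) to $(x_j,w)$ gives $0<\Phi_j<|T|$ and $\delta_j\ge0$. Moreover,
$$\Phi_{j+1}-\Phi_j=\delta_j+\bigl(g_{x_{j+1}}(p_{j+1})-g_{x_j}(p_{j+1})\bigr).$$
The bracket is zero if $j+1$ is not a record. If $j+1$ is a record, the bracket is a positive integer, by the first inequality of (2) applied to $(v_{j+1},x_j)$. Summing over $j$ gives $R-1+\sum_j\delta_j<|T|$, and hence
$$R+\sum_{j=1}^{M-2}\delta_j\le|T|. \tag{4}$$

*The non-records.* For each slope value, list in increasing order the non-record indices $i\le M-1$ for which $v_i$ has that slope. Call two consecutive indices $a<b$ in such a list a *link*. The number of non-records is at most $|T|$ plus the number of links.

For a link $(a,b)$, (2) says that $g_{v_b}-g_{v_a}$ is negative at $p_a$ and positive at $p_b$. So there is $j$ with $a\le j<b$ and $\partial_jv_a<\partial_jv_b$. Assign the link to one such $j$. Since $a\le j$ is not a record, $t(x_j)<t(v_a)=t(v_b)$. Applying (3) to $(v_a,w)$ and to $(x_j,v_b)$ gives
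$$\partial_jw\le\partial_jv_a<\partial_jv_b\le\partial_jx_j .$$

Two different links $(a,b)$ and $(a',b')$ assigned to the same $j$ have different slopes, because links of equal slope have disjoint ranges $[a,b)$. Say $t(v_a)<t(v_{a'})$. Since $a\le j<b'$, applying (3) to $(v_a,v_{b'})$ gives $\partial_jv_{b'}\le\partial_jv_a$.

Thus the intervals $[\partial_jv_a,\partial_jv_b]$ of the links assigned to $j$ have disjoint interiors. Each has length at least 1, and all lie in an interval of length $\delta_j$. So at most $\delta_j$ links are assigned to $j$. By (4),
$$M-1\le R+|T|+\sum_j\delta_j\le2|T|. \qquad ∎$$

For each non-leaf slab $T$, greedily choose a maximal family of disjoint thin $T$-pairs. These choices are made separately for each $T$, always within $Y_I$. Let $Z_I$ be $Y_I$ with all members of all chosen pairs removed. By maximality,
$$\text{no thin pair has both members in }Z_I. \tag{5}$$

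The sizes of the slabs of $I$ sum to $O(|I|L)$, so Lemma 6 gives $|Y_I\setminus Z_I|=O(\rho|I|L)$. Summed over all windows, this is $O(\rho kL^2)=O(N\sqrt k\,L^2)$. A one-site window has no conflicts and no $T$-pairs, so nothing is removed there. This proves (a). Both prunings take polynomial time.

### 3.3 Counting the slopes in the cells

Fix $f$ and $\mathcal I$ as in (c). For $I\in\mathcal I$, put
$$X_I=\{t_I(v):v\in Z_I\cap V_I\}.$$
Let $C_I$ be the set of members of $Z$ that rank $I$ first or second. Then $\sum_I|C_I|\le2N$.

**Lemma 7.** There is a planar graph $\Gamma$ with vertex set $\mathcal I$ such that every vertex $z\notin V_I$ prefers some $\Gamma$-neighbor of $I$ to $I$.

*Proof.* For each $I\in\mathcal I$, add a new vertex $a_I$ adjacent to all $q_i$ with $i\in I$. The windows are disjoint intervals, so this can be done without crossings inside the face bordered by $Q$. Distances still refer to $H$.

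If $v\in V_I$ and $i\in I$ attains $F_v(I)$, then by the triangle inequality every shortest path from $q_i$ to $v$ lies in $V_I$. So the sets $V_I\cup\{a_I\}$ are connected. Contract each of them, and let $\Gamma$ be the resulting simple planar graph.

Let $z\notin V_I$, and let $i\in I$ attain $F_z(I)$. Walk from $a_I$ to $q_i$ and then along a shortest path to $z$. Let $w$ be the first vertex outside $V_I\cup\{a_I\}$, say $w\in V_J$. Then $J$ is a neighbor of $I$, and
$$F_z(J)\le F_w(J)+d_H(w,z)<F_w(i)+d_H(w,z)=F_z(I). \qquad ∎$$

**Lemma 8.** If $I$ has degree at most 11 in $\Gamma$, then $|X_I|=O\bigl(L\,(1+|C_I|/\rho)\bigr)$.

*Proof.* Assume $X_I\ne\emptyset$, and write $I=[l,r]$. Let $S$ consist of the endpoints of the neighbors of $I$, together with one arbitrary site outside $I$. Thus $1\le|S|\le23$. For $s\in S$, define
$$\mu_s(z)=g_z(s)-F_z(I),\qquad A_s=\Bigl\{z\in Y_I:\ \mu_s(z)\ge\min_{v\in V_I}\mu_s(v)\Bigr\}.$$
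Clearly $Z_I\cap V_I\subseteq A_s$.

For any vertices $x,y$, if we put $h=g_y-g_x$ and $\gamma=F_y(I)-F_x(I)$, then
$$\min_Ih\le\gamma\le\max_Ih,\qquad \mu_s(y)-\mu_s(x)=h(s)-\gamma. \tag{6}$$
We establish three facts about the sets $A_s$.

**(i)** *If $x\in A_s$, and $y\in Y_I$ dominates $x$ at $s$, then $y\in A_s$.*

This follows from (6), since $h(s)\ge\max_Ih\ge\gamma$.

**(ii)** *$\bigcap_{s\in S}A_s\subseteq C_I$.*

Let $z\in Y_I\setminus C_I$. Then $z$ prefers two distinct windows $J,J'$ to $I$. By Lemma 7 we may take $J$ to be a neighbor of $I$. Choose $p\in J$ and $p'\in J'$ with $F_z(p),F_z(p')<F_z(I)$. The closed arc between $p$ and $p'$ that avoids $I$ contains an endpoint $s$ of $J$, and $s\in S$.

Let $v\in V_I$ minimize $\mu_s$, and put $h=g_z-g_v$ and $\gamma=F_z(I)-F_v(I)$. Since $F_v(p),F_v(p')>F_v(I)$, we have $h(p),h(p')<\gamma$. By (6), $h(c)\ge\gamma$ for some $c\in I$. If $h(s)\ge\gamma$, the four sites $c,p,s,p'$ would contradict Lemma 4. Hence $h(s)<\gamma$, so $\mu_s(z)<\mu_s(v)$ and $z\notin A_s$.

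**(iii)** *Suppose $s$ comes before $s'$ on the way around the cycle from $r+1$ to $l-1$. If $x\in A_{s'}\setminus A_s$ and $y\in A_s\setminus A_{s'}$, then $t(x)\le t(y)$.*

With $h$ and $\gamma$ as in (6), the hypotheses give $h(s)>\gamma>h(s')$. If $t(x)>t(y)$, then (1) and (6) give $h(l)\ge\gamma\ge h(r)$ and $h(l)>h(r)$. Then $h$ falls, rises, falls and rises along $l,r,s,s',l$, contradicting Lemma 4.

By (iii), each two distinct sites $s,s'\in S$ have a *threshold* slope such that $A_s\cap Y_T$ and $A_{s'}\cap Y_T$ are nested for every slab $T$ avoiding it. Indeed, take the largest slope in $A_{s'}\setminus A_s$, or any slope if that set is empty. There are $O(1)$ thresholds, so only $O(L)$ slabs contain one.

Call a slab *branching* if both its children meet $X_I$. There are exactly $|X_I|-1$ branching slabs. Let $T$ be a branching slab containing no threshold. The sets $A_s\cap Y_T$ form a chain under inclusion. Choose $s$ giving the smallest one. By (ii), $A_s\cap Y_T\subseteq C_I$.

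Since $T$ is branching, there is a $T$-pair $(v,v')$ with both members in $Z_I\cap V_I$. By (5) it is not thin, so more than $\rho$ members of $Y_T$ dominate $v$ or $v'$ at $s$. By (i), they all lie in $A_s$. Therefore $|C_I\cap Y_T|>\rho$.

Each vertex lies in $O(L)$ of the sets $Y_T$. So there are $O(L|C_I|/\rho)$ branching slabs without a threshold, and the lemma follows. ∎

A planar graph has average degree less than 6, so at least half of the windows in $\mathcal I$ have degree at most 11. By Lemma 8, their total contribution to $\sum_I|X_I|$ is
$$O\bigl(L(|\mathcal I|+N/\rho)\bigr)=O\bigl(L(|\mathcal I|+\sqrt k)\bigr).$$
Delete these windows from $\mathcal I$ and repeat the argument. Deletion can only enlarge the cells of the remaining windows, and hence their sets $X_I$. The family at least halves in each round, so the total is $O(L|\mathcal I|+L^2\sqrt k)$. This proves (c) and completes the proof of Proposition 5. ∎

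## 4. Distances through one shortest path

Our labels have the following form. Each vertex has an *out-table* and an *in-table*, each listing keys with integer values. The *answer* for $(u,v)$ is the minimum, over keys common to the out-table of $u$ and the in-table of $v$, of the sum of the two values. It is $\infty$ if there is no common key.

Taking the union of systems of tables with disjoint key sets takes the minimum of their answers. We use polynomially many keys and values of magnitude $O(n)$, so an entry takes $O(L)$ bits. The decoder needs no knowledge of the graph.

**Proposition 9.** Let $Q=q_1\dots q_k$ be a shortest path in an $n$-vertex planar graph $G$. There are tables with $O(\sqrt k\,L^4)$ entries per vertex whose answer for every pair $(u,v)$ is
$$d_Q(u,v)=\min_i\bigl(d_G(u,q_i)+d_G(q_i,v)\bigr).$$

*Proof.* For $k=1$, use $q_1$ as the only key. Let $k\ge2$.

**Reduction to facial paths.** Fix an embedding. A shortest path has no chords. Each non-path edge at an internal vertex of $Q$ attaches on the left or on the right. Declare the non-path edges at $q_1$ and $q_k$ to attach on the left.

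Let $G_1$ be the component of $Q$ after deleting all right edges, and $G_2$ its component after deleting all left edges. The path $Q$ is facial in both.

Take a walk attaining $d_Q(u,v)$, and replace the part between its first and last visits to $Q$ by the corresponding subpath of $Q$. The part up to the first visit lies in $G_1$ or in $G_2$, and the same is true of the remainder. Hence $d_Q(u,v)$ is the minimum of
$$\Delta(u,v)=\min_i\bigl(d_{H'}(q_i,u)+d_H(q_i,v)\bigr)$$
over the choices $H',H\in\{G_1,G_2\}$ with $u\in V(H')$ and $v\in V(H)$.

It suffices to build tables for one choice of $H',H$. Write $g'_u(i)=d_{H'}(q_i,u)$ and $g_v(i)=d_H(q_i,v)$. Let $c(u,v)$ be the leftmost minimizer of $g'_u+g_v$.

**Groups and classes.** Apply Proposition 5 to $Z=V(H)$. By (a), at least half of the vertices are each missing from only $O(\sqrt k\,L^2)$ sets $Z_I$. These vertices form the first *group*. A member $v$ of this group is *regular* on $I$ if $v\in Z_I$. Repeat with $Z$ equal to the set of remaining vertices.

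This partitions $V(H)$ into $O(L)$ groups. Each vertex is irregular on $O(\sqrt k\,L^2)$ windows, and regular on all one-site windows.

A *class on $I=[l,r]$* consists of all vertices of one group that are regular on $I$ and have one given slope there. By (b), a nonempty class $K$ has a common pattern $P_K$:
$$g_v(i)=g_v(l)+P_K(i)\qquad(v\in K,\ i\in I). \tag{7}$$

Let $\mathcal W(v)$ be the set of windows whose parent is either the root or a window on which $v$ is irregular. Then $|\mathcal W(v)|=O(\sqrt k\,L^2)$.

Make the same definitions in $H'$, with the same windows, obtaining sets $\mathcal W'(u)$.

**The tables.** The keys are the classes, each identified by its side ($H$ or $H'$), group, window and slope. A class $K$ of $H$ on $I=[l,r]$ is used as follows.

- A vertex $v\in K$ with $I\in\mathcal W(v)$ stores $K$ in its in-table, with value $g_v(l)$.
- A vertex $u$ with $I\in\mathcal W'(u)$ stores $K$ in its out-table if $c(u,v)\in I$ for some $v\in K$. The value is $\min_{i\in I}\bigl(g'_u(i)+P_K(i)\bigr)$.

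Classes of $H'$ are used symmetrically, with the two sides and the two tables exchanged.

**Correctness.** By (7), a common key on the window $I$ contributes
$$\min_{i\in I}\bigl(g'_u(i)+g_v(i)\bigr)\ge\Delta(u,v),$$
with equality if $c(u,v)\in I$.

Descend from the root towards the site $c(u,v)$. Stop at the first window $I$ on which at least one of $u,v$ is regular. Such a window exists because all vertices are regular on one-site windows. By this choice, $I\in\mathcal W'(u)\cap\mathcal W(v)$. If $v$ is regular on $I$, then its class on $I$ is a common key. The other case is symmetric. So the answer is $\Delta(u,v)$.

**Size.** A vertex stores $O(\sqrt k\,L^2)$ classes under the first rule.

For the second rule, fix $u$ and put $f(i)=g'_u(i)+i/(k+1)$. This function is generic, and $c(u,v)$ is the unique minimizer of $f+g_v$. Fix a group of $H$, and let $\mathcal I$ be the windows of $\mathcal W'(u)$ at one depth. If $c(u,v)\in I\in\mathcal I$, then $v\in V_I$. By (c), $u$ stores $O(L|\mathcal I|+L^2\sqrt k)$ classes of this group on these windows.

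Summing over depths gives $O(L|\mathcal W'(u)|+L^3\sqrt k)=O(\sqrt k\,L^3)$. Summing over groups gives $O(\sqrt k\,L^4)$. The other side is symmetric. ∎

## 5. Distance labels

We use the planar separator lemma in the following form ([LT, proof of Lemma 2]; see also [Tho]). Given a planar graph with a rooted spanning tree and nonnegative vertex weights, there are at most three root paths whose removal leaves only components of at most $2/3$ of the total weight. They can be found in polynomial time. A *root path* is a tree path starting at the root.

**Lemma 10.** In a planar graph with $O(n)$ vertices and a rooted spanning tree, one can assign $O(L)$ root paths to each vertex so that every $u$–$v$ path meets a root path assigned to both $u$ and $v$.

*Proof.* Process vertex sets $A$ recursively, starting with all vertices. Apply the separator lemma to the whole graph, with weight 1 on $A$ and 0 elsewhere. Assign the resulting paths to every member of $A$. Recurse on the nonempty intersections of $A$ with the components left by these paths. The recursion has depth $O(L)$.

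Consider the last set $A$ containing both $u$ and $v$. Its paths either contain one of $u,v$ or separate them. In both cases every $u$–$v$ path meets one of them. ∎

**Proof of Theorem 2.** Take a breadth-first search tree of $G$. For $j\ge0$, let *band $j$* consist of the vertices with depth in $[jD,(j+2)D)$. Each vertex lies in at most two bands. Each path of length at most $D$ lies within some band.

For each nonempty band, delete all deeper vertices and, if $j>0$, contract all shallower vertices to a root. The search tree gives a spanning tree of this planar graph. Apply Lemma 10. After the contracted root is discarded, each nonempty root path is a shortest path of $G$ with at most $2D$ vertices.

Each vertex of $G$ is now assigned $O(L)$ shortest paths. If $d(u,v)\le D$, then a shortest $u$–$v$ path meets some $Q$ assigned to both, and so $d_Q(u,v)=d(u,v)$. Also $d_Q(u,v)\ge d(u,v)$ for every $Q$.

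Apply Proposition 9 in $G$ to each assigned path $Q$, keeping its entries only at the vertices to which $Q$ is assigned. The union of these tables has $O(\sqrt D\,L^5)$ entries per vertex, which take $O(\sqrt D\,L^6)$ bits. ∎

**Proof of Theorem 1(1).** Fix one shortest path for each pair at distance greater than $D$. Each has more than $D$ vertices, so the greedy algorithm finds a set of $O(nL/D)$ vertices meeting all of them. Use these vertices as additional keys, stored in both tables of every vertex, with distances as values.

Together with the tables of Theorem 2, this answers every query exactly. Taking $D=\lceil n^{2/3}/L^2\rceil$, the number of entries per vertex is
$$O\bigl(\sqrt D\,L^5+nL/D\bigr)=O(n^{1/3}L^4).$$
Each entry takes $O(L)$ bits. All steps are deterministic and take polynomial time. ∎

The exponent $1/2$ in Theorem 2 is therefore optimal as well: a smaller one would, by the same argument, contradict the $\Omega(n^{1/3})$ lower bound.

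**Proof of Corollary 3.** Subdividing all edges into unit edges gives a planar graph with $O(nW)$ vertices, so Theorem 1 gives the upper bound.

For the lower bound, [GPPR] show that planar graphs with $O(m^2)$ vertices and positive integer edge lengths $O(m)$ require labels of $\Omega(m)$ bits; see also [AGMW, Section 1]. Subdividing their edges into pieces of length at most $W$ gives $O(m^2+m^3/W)$ vertices. Since $W\le\sqrt n$, this is at most $n$ when $m$ is a sufficiently small constant multiple of $(nW)^{1/3}$. ∎

## 6. Hub labels

It remains to replace each class by actual vertices. Within a class, finding a hub is a planar reachability problem, which we handle by Thorup's method [Tho].

**Lemma 11.** Let $K$ be a class of $H$ on $I=[l,r]$. There are vertex sets $S_K(i)$ for $i\in I$, and $S_K(v)$ for $v\in K$, each of size $O(L^2)$, such that $S_K(i)\cap S_K(v)$ always contains a vertex of a shortest $q_i$–$v$ path in $H$.

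*Proof.* Put
$$\psi(w)=\min_{i\in I}\bigl(d_H(q_i,w)-P_K(i)\bigr).$$
This function changes by at most 1 along an edge. Call a path *ascending* if $\psi$ increases by 1 along each of its edges. Ascending paths are shortest paths.

By (7), $\psi(v)=g_v(l)$ for $v\in K$. Also $\psi(q_i)\le-P_K(i)$ for $i\in I$. Hence $\psi(v)-\psi(q_i)\ge d_H(q_i,v)$, and every shortest $q_i$–$v$ path is ascending.

Take the union of all ascending paths starting at the vertices $q_i$, $i\in I$. Add a root adjacent to these $q_i$, inside the face bordered by $Q$. Form a spanning tree in which these $q_i$ are the children of the root, and the parent of every other vertex is a predecessor on an ascending path. With the root discarded, all root paths are ascending. Apply Lemma 10, and put a balanced binary search tree on the vertices of each assigned path, in path order.

For each path $B$ assigned to $q_i$, find the first vertex $\alpha$ of $B$ reachable from $q_i$ by an ascending path, if there is one. Put $\alpha$ and its search-tree ancestors into $S_K(i)$.

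For each path $B$ assigned to $v\in K$, find the last vertex $\beta$ of $B$ from which $v$ is reachable by an ascending path, if there is one. Put $\beta$ and its ancestors into $S_K(v)$. All these sets have size $O(L^2)$.

A shortest $q_i$–$v$ path meets some $B$ assigned to both ends. For this $B$, both $\alpha$ and $\beta$ exist, and $\alpha$ is no later than $\beta$. Their lowest common ancestor lies between them on $B$, and hence on an ascending path from $q_i$ to $v$. It belongs to both sets. ∎

**Proof of Theorem 1(2).** Start with the tables of Theorem 1(1). The hitting-set keys are already vertices, and we keep them as hubs.

Consider a class $K$ of $H$ in an application of Proposition 9. If $v$ stores $K$ under the first rule, give $v$ the hubs $S_K(v)$. If $u$ stores $K$ under the second rule, give $u$ the hubs $S_K(i)$, where $i$ attains the stored minimum. Treat classes of $H'$ symmetrically.

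Suppose the key $K$ attains the answer for $(u,v)$. Then
$$d_G(u,v)=d_{H'}(u,q_i)+d_H(q_i,v).$$
Since $H$ and $H'$ are subgraphs of $G$, the common hub supplied by Lemma 11 lies on a shortest $u$–$v$ path in $G$.

Each table entry has become $O(L^2)$ hubs, so every vertex has $O(n^{1/3}L^6)$ hubs. The construction is again deterministic and takes polynomial time. ∎

We have not optimized the logarithmic factors. The proof uses undirectedness to bound the range of slopes on a window, and we leave the optimal exponent for directed planar graphs open.
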